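\documentclass[11pt,letterpaper,twoside,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\om}{\omega}
\newcommand{\Hil}{\mathbf{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Large-data blowup of the De Gregorio model]{On large-data finite-time blowup of\\ the De Gregorio model on the real line}
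\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a general blowup criterion for the De Gregorio model on the real line. Let $\om_0$ be smooth, compactly supported and non-trivial. Suppose that, in the convex hull of its support, every zero of $\om_0$ at which the Hilbert transform of $\om_0$ is positive is simple. Then the solution blows up at a finite time $T$. Its amplitude and the diameter of its support are both comparable to $(T-t)^{-1}$, as for the expanding self-similar solutions. No symmetry, sign condition or closeness to a profile is assumed, and the proof uses no computer assistance. The main new tool is a pointwise estimate showing that the strain and the Jacobian of the flow are almost log-concave wherever the strain dominates the vorticity.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the initial value problem for the De Gregorio equation
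\begin{equation}\label{eqt:DG}
\om_t+u\om_x=u_x\om,\qquad u_x=\Hil(\om),\qquad \om(\cdot,0)=\om_0\in C_c^\infty(\R),
\end{equation}
where
\[
\Hil(\om)(x)=\frac1\pi P.V.\int_\R\frac{\om(y)}{x-y}\dd y,\qquad u(x)=\frac1\pi\int_\R\om(y)\ln|x-y|\dd y .
\]
Any other normalization of $u$ changes the solution by a time-dependent translation. De Gregorio \cite{DG90,DG96} obtained \eqref{eqt:DG} by restoring advection to the Constantin--Lax--Majda equation $\om_t=\om\Hil(\om)$, a model of vortex stretching in the $3$D Euler equations. For that earlier model the blowup problem has a complete answer: a solution blows up if and only if $\om_0$ has a zero at which $\Hil(\om_0)>0$ \cite{CLM85}. Advection can prevent this singularity, and one would like to know for which data it fails to do so.

Chen, Hou and Huang \cite{CHH21} gave the first smooth solutions of \eqref{eqt:DG} that blow up. With computer assistance, they constructed an expanding self-similar solution
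\begin{equation}\label{eqt:selfsimilar}
\om(x,t)=(T-t)^{c_\om}\,\Omega\Big(\frac{x}{(T-t)^{c_l}}\Big),\qquad c_l=c_\om=-1,
\end{equation}
and proved its stability under small odd perturbations. The same scaling was observed numerically by Lushnikov, Silantyev and Siegel \cite{LSS21}. Huang, Tong and Wei \cite{HTW23} identified the profile with the leading eigenfunction of a compact operator, and found infinitely many other compactly supported profiles with the same exponents. Recently, Huang and Li \cite{HL26} proved by hand that a finite-codimensional set of odd data near the leading profile blows up asymptotically self-similarly.

These results describe odd solutions that start at or near a profile. They leave open which general data blow up, and whether the exponents in \eqref{eqt:selfsimilar} have any meaning far from the profiles. Our main theorem addresses both questions. Let $[0,T)$ be the maximal lifespan of the smooth solution, let $\cS(t)$ be the convex hull of the support of $\om(\cdot,t)$, and let $L(t)$ be the length of $\cS(t)$.

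\begin{theorem}\label{thm:main}
Let $\om_0\in C_c^\infty(\R)$ be non-trivial, and assume that
\begin{equation}\label{eqt:N}\tag{N}
\om_0'(x)\neq0\quad\text{at every }x\in\cS(0)\text{ such that }\om_0(x)=0\text{ and }\Hil(\om_0)(x)>0 .
\end{equation}
Then $T<\infty$, and for all $t\in[0,T)$,
\begin{equation}\label{eqt:rates}
\|\om(t)\|_{L^\infty}\asymp\max_{\cS(t)}u_x(\cdot,t)\asymp L(t)\asymp\frac1{T-t},\qquad \|\om(t)\|_{L^1}\asymp\frac1{(T-t)^2},
\end{equation}
with constants depending only on $\om_0$.
\end{theorem}

In words, the De Gregorio model blows up whenever the Constantin--Lax--Majda blowup points in $\cS(0)$ are all non-degenerate, and it then does so with the exponents $c_l=c_\om=-1$. The existence of at least one such point need not be assumed, since it follows from \eqref{eqt:N}. The datum may change sign any number of times and may have non-zero mean. Note that the endpoints of $\cS(0)$ are degenerate zeros, so \eqref{eqt:N} requires $\Hil(\om_0)\le0$ there. Here are three consequences.

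\begin{corollary}\label{cor:main}
\begin{enumerate}
\item \textbf{A dichotomy for all data.} For every non-trivial $\om_0\in C_c^\infty(\R)$, either $T<\infty$ and \eqref{eqt:rates} holds, or $\om_0$ has a degenerate zero in $\cS(0)$ along whose trajectory $u_x>0$ for all $t\in[0,T)$.
\item \textbf{Open sets of large data.} Let $\theta_0\in C_c^\infty(\R)$ be non-negative and non-trivial, and suppose that its critical points in $\{\theta_0>0\}$ are non-degenerate. Fix a compact interval containing its support. Then $T<\infty$ and \eqref{eqt:rates} holds for every smooth $\om_0$ that is supported in this interval and is sufficiently close to $\theta_0'$ in $C^1$.
\item \textbf{Odd signed data.} Let $\om_0\in C_c^\infty(\R)$ be odd, negative on $(0,a)$ and zero on $[a,\infty)$. If $\om_0'(0)\ne0$, then $T<\infty$ and \eqref{eqt:rates} holds.
\end{enumerate}
\end{corollary}

The hypothesis in (2) is generic among non-negative bumps: by Sard's theorem, $e^{cx}\theta_0(x)$ satisfies it for almost every $c$. The non-degeneracy in Theorem \ref{thm:main} cannot be dropped. Indeed, Hou, Qin and Song \cite{HQS26} have proved that the data in (3) with $\om_0'(0)=0$ give global solutions. In that class, \eqref{eqt:N} is therefore necessary and sufficient for blowup. We do not prove that the rescaled solution converges to a profile; see Section \ref{sec:remarks}.

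The proof compares everything with one number, the excess circulation
\[
h(t)=\max_x\int_{-\infty}^x\om\dd y-\max\Big\{0,\int_\R\om\dd y\Big\}.
\]
A short computation gives $h'\gtrsim h^2/L$, and the real task is to show that $\|\om\|_{L^\infty}+L\lesssim\sqrt h$. Large vorticity can only be produced near zeros of $\om$ that are stretched for all time. We prove that near such a zero the flow map has bounded distortion, uniformly in time, so that $|\om|$ is comparable to the distance from the zero. Once a particle leaves this region, it is stretched by at most a bounded factor. Two ingredients enter. The first is a family of pointwise concavity inequalities (Theorem \ref{thm:concavity}). The second is the observation that local averages of $u_x-i\om$ solve the Constantin--Lax--Majda equation approximately, with an error controlled at every scale by a single positive quantity (Lemma \ref{lem:averages}).

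Equation \eqref{eqt:DG} is the case $a=1$ of the family $\om_t+au\om_x=u_x\om$ of Okamoto, Sakajo and Wunsch \cite{OSW08}. Self-similar profiles for this family were constructed by Elgindi and Jeong \cite{EJ20}, for small $|a|$ or in H\"older classes, and by Huang, Qin, Wang and Wei \cite{HQWW24} for all $a\le1$. For $a=1$, Lei, Liu and Ren \cite{LLR20} proved global regularity for data of one sign with a sufficiently regular square root. On the circle, Jia, Stewart and \v{S}ver\'ak \cite{JSS19} proved stability of the ground states, and Chen \cite{Che25} proved global regularity for a class of odd signed data.

Our starting point, a Riccati equation along trajectories with a force of definite sign, is not a new idea. Bauer, Kolev and Preston \cite{BKP16} found such a structure for $a=-1/2$, in Ermakov--Pinney form. A positive force identity and the resulting Lagrangian convexity are also central to the global regularity results of \cite{HQS26}. The quantity $\om_x^2-2\om\om_{xx}$, which we follow along trajectories, appears in a pointwise identity for profiles in \cite{HTW23}. Our concavity inequalities are in the spirit of the differential Harnack estimates of Li and Yau \cite{LY86}, and we use them much as the Schwarzian derivative is used in one-dimensional dynamics \cite{dMvS93}.

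Section \ref{sec:preparation} derives the equations along trajectories and reduces Theorem \ref{thm:main} to an a priori estimate. Section \ref{sec:concavity} proves the concavity inequalities. Section \ref{sec:averages} describes the solution near a particle that keeps being stretched, and Section \ref{sec:zero} applies this near the zeros of $\om$. The a priori estimate is proved in Section \ref{sec:proof}.

\section{The equation along trajectories}\label{sec:preparation}
We use the standard local theory (see, e.g., \cite{EJ20,CHH21}). The solution is smooth and compactly supported on $[0,T)$, and if $T<\infty$ then $\int_0^T\|\om\|_{L^\infty}\dd t=\infty$. As in \cite{BKM84}, this follows from the $H^k$ energy estimate and the logarithmic bound for $\|\Hil(\om)\|_{L^\infty}$. We always assume $\om_0\not\equiv0$. Constants in $\lesssim$ and $\asymp$ may depend on $\om_0$, but never on the time or the particle.

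Let $X(\alpha,t)$ be the flow of $u$, and let $D_t=\partial_t+u\partial_x$. We call $\alpha$ the label of a particle, and we regard the Jacobian $J=\partial_\alpha X$ as a function of either $\alpha$ or $x=X(\alpha,t)$. Then
\begin{equation}\label{eqt:cauchy}
D_tJ=u_xJ,\qquad \om=J\,\om_0(\alpha),\qquad \cS(t)=X(\cS(0),t).
\end{equation}
The symmetry $\om(x)\mapsto-\om(-x)$ of \eqref{eqt:DG} will be called reflection.

\subsection{A Riccati equation}
The function $Z(\zeta,t)=\frac1\pi\int_\R\frac{\om(y,t)}{\zeta-y}\dd y$ is holomorphic in the upper half-plane $\C_+$, is smooth up to the boundary, and equals $u_x-i\om$ on $\R$. For $x\in\R$, define
\begin{equation}\label{eqt:GQ}
G(\zeta)=\int_0^1Z(x+r\zeta,t)\dd r,\qquad Q(x,t)=\frac1\pi\iint_{\C_+}|G'|^2 .
\end{equation}
We have $|G|+|\zeta G'|=O(|\zeta|^{-1}\ln|\zeta|)$ at infinity. Since $G$ is not constant, $Q>0$.

\begin{lemma}\label{lem:riccati}
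Let $x=x(t)$ in \eqref{eqt:GQ} be a trajectory, and write $G=A+iB$ on $\R$. Then
\begin{equation}\label{eqt:G}
\partial_tG=\frac{G^2}2-Q+\frac1\zeta\int_0^\zeta y^2G'(y)^2\dd y-\frac\zeta\pi\int_\R\frac{A(y)B'(y)}{y-\zeta}\dd y,\qquad\zeta\in\C_+.
\end{equation}
In particular,
\begin{equation}\label{eqt:riccati}
D_tu_x=\tfrac12(u_x^2-\om^2)-Q .
\end{equation}
\end{lemma}

\begin{proof}
Put $f=-\om$. Then $yA(y)=u(x+y)-u(x)$ and $yB(y)=\int_x^{x+y}f$. We differentiate the second identity in time and integrate by parts to get
\[
y\,\partial_tB=2\int_x^{x+y}u_xf-yA(y)f(x+y).
\]
Since $Z(x+y)=(yG)'$, we have $f(x+y)=B+yB'$ and $Z^2=(yG^2)'+y^2G'^2$. Also $2u_xf=\im Z^2$ and $2AB=\im G^2$. Hence
\[
\partial_tB=\im\Big(\frac{G^2}2+\frac1y\int_0^y r^2G'(r)^2\dd r\Big)-yAB' .
\]
A bounded holomorphic function that vanishes at infinity is determined by its imaginary part on $\R$. The one with imaginary part $yAB'$ is
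\[
\frac1\pi\int_\R\frac{yAB'}{y-\zeta}\dd y=\frac1\pi\int_\R AB'\dd y+\frac\zeta\pi\int_\R\frac{AB'}{y-\zeta}\dd y .
\]
By Green's formula, $\int_\R AB'=\iint_{\C_+}|G'|^2=\pi Q$. This proves \eqref{eqt:G}. Letting $\zeta\to0$ and taking real parts gives \eqref{eqt:riccati}.
\end{proof}

The second derivative of $Q$ has a positivity of its own, which is the basis of Section \ref{sec:concavity}.

\begin{lemma}\label{lem:R}
There is a function $R(x,t)\ge0$ such that
\begin{equation}\label{eqt:R}
Q_x^2\le QR,\qquad 2Q_{xx}=3R-\om_x^2-u_{xx}^2 .
\end{equation}
\end{lemma}

\begin{proof}
Write $Z(x)=\int_0^\infty z(k)e^{ikx}\dd k$, where $z$ is bounded and rapidly decreasing. Set
\[
\gamma_j(\xi)=\int_\xi^\infty\big(i(k-\xi)\big)^jz(k)e^{ikx}\frac{\mathrm{d}k}k,\qquad j=0,1 .
\]
Then $G(\zeta)=\int_0^\infty\gamma_0(\xi)e^{i\xi\zeta}\dd\xi$, so $Q=\int_0^\infty\xi|\gamma_0|^2\dd\xi$ by Plancherel's theorem. Define $R=4\int_0^\infty\xi|\gamma_1|^2\dd\xi$. Since $\partial_x\gamma_0=\gamma_1+i\xi\gamma_0$, we have $Q_x=2\re\int_0^\infty\xi\overline{\gamma_0}\gamma_1\dd\xi$, and the inequality follows.

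Each of $Q$, $R$ and $|Z_x|^2=\om_x^2+u_{xx}^2$ is the integral of $z(k)\overline{z(l)}e^{i(k-l)x}$ against a symmetric kernel. For $k\le l$, these kernels are
\[
\frac1{kl}\int_0^k\xi\dd\xi=\frac k{2l},\qquad\frac4{kl}\int_0^k\xi(k-\xi)(l-\xi)\dd\xi=\frac{k^2(2l-k)}{3l},\qquad kl,
\]
respectively. The identity in \eqref{eqt:R} thus reduces to $-(l-k)^2k/l=k^2(2l-k)/l-kl$.
\end{proof}

Besides $u_x$, we will use the shifted strain
\begin{equation}\label{eqt:v}
v=u_x+s(t),\qquad s(t)=\frac2{1+t}.
\end{equation}
The shift keeps $v$ away from zero on bounded time intervals wherever $u_x\ge0$. Since $s'=-s^2/2$, equations \eqref{eqt:cauchy} and \eqref{eqt:riccati} give
\begin{equation}\label{eqt:monotone}
D_t\Big(\frac{u_x}J\Big)=-\frac{u_x^2+\om^2+2Q}{2J},\qquad D_t\Big(\frac vJ\Big)=-\frac{v^2+\om^2+2Q}{2J}.
\end{equation}

\begin{corollary}\label{cor:particle}
The following hold along every trajectory, for $0\le t_0<t<T$.
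\begin{enumerate}
\item The ratios $u_x/J$ and $v/J$ are strictly decreasing. If $u_x(t_0)\le0$, then $u_x(t)<0$.
\item If $\om\ne0$, then $\int_0^T|\om|\dd t\le2\pi$ and $|\om(t)|\le|\om(t_0)|+\max\{u_x(t_0),0\}^2/|\om(t_0)|$.
\item If $a>0$, $u_x(t_0)\le a$ and $t\le t_0+1/a$, then $u_x(t)\le2a$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) follows from \eqref{eqt:monotone}, and (3) from $D_tu_x\le u_x^2/2$. For (2), the ratio $q=u_x/|\om|$ satisfies $D_tq\le-|\om|(1+q^2)/2$. Hence $D_t\arctan q\le-|\om|/2$. Moreover, $|\om|(1+q^2)$ is non-increasing while $q\ge0$, and $|\om|$ decreases once $q<0$.
\end{proof}

\subsection{The excess circulation}
Let $\theta(x,t)=\int_{-\infty}^x\om\dd y$. Integrating \eqref{eqt:DG} gives
\begin{equation}\label{eqt:flux}
D_t\theta=2\int_{-\infty}^x\om\Hil(\om)\dd y=\frac2\pi\iint_{y<x<y'}\frac{\om(y)\om(y')}{y-y'}\dd y\dd y'.
\end{equation}
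In particular, $m=\int_\R\om$ is conserved. Recall that $h(t)=\max\theta(\cdot,t)-\max\{0,m\}$.

\begin{proposition}\label{prop:h}
Assume \eqref{eqt:N}. Then $h$ is positive, non-decreasing and locally Lipschitz. Moreover, $\osc\theta\lesssim h$, $\max_{\cS(t)}u_x\ge4h/(\pi L)$, and for almost every $t$,
\begin{equation}\label{eqt:h}
\frac{2h^2}{\pi L}\le h'\lesssim h\max_{\cS(t)}u_x .
\end{equation}
\end{proposition}

\begin{proof}
Let $x$ be a zero of $\om$, and put $\Theta(y)=\theta(x)-\theta(y)$, which vanishes to second order at $x$. Integration by parts gives
\begin{equation}\label{eqt:Theta}
u_x(x)=\frac1\pi\int_\R\frac{\Theta(y)}{(x-y)^2}\dd y,\qquad D_t\theta(x)=\frac4\pi\iint_{y<x<y'}\frac{\Theta(y)\Theta(y')}{(y'-y)^3}\dd y\dd y'.
\end{equation}
If $h(0)=0$, then $\theta(\cdot,0)$ attains its maximum at an endpoint of $\cS(0)$. That endpoint is a degenerate zero, and $\Hil(\om_0)>0$ there by \eqref{eqt:Theta}. This contradicts \eqref{eqt:N}, so $h(0)>0$.

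The functions $\max\theta$ and $\min\theta$ are locally Lipschitz in time. Where they are differentiable, their derivatives equal $D_t\theta$ at any extremal point. At such a point $\Theta$ has one sign, so both functions are non-decreasing. It follows that $h\ge h(0)$ and $\osc\theta\le h+\max\{0,m\}-\min\theta(\cdot,0)\lesssim h$.

At a maximum point we have $0\le\Theta\le\osc\theta$ on $\R$, and $\Theta\ge h$ outside $\cS(t)$. Restricting the integrals in \eqref{eqt:Theta} to the complement of $\cS(t)$ gives the two lower bounds. Replacing $\Theta(y')$ by $\osc\theta$ gives $D_t\theta(x)\le2u_x(x)\osc\theta$.
\end{proof}

\subsection{Main result}
The quantitative form of Theorem \ref{thm:main} is the following a priori estimate.

\begin{theorem}\label{thm:apriori}
Assume \eqref{eqt:N}. Then, for all $t\in[0,T)$,
\[
\|\om(t)\|_{L^\infty}+\max_{\cS(t)}u_x(\cdot,t)+L(t)\lesssim\sqrt{h(t)} .
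\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:apriori} and \eqref{eqt:h}, $-(h^{-1/2})'\asymp1$ almost everywhere. Hence $T<\infty$. The continuation criterion and Theorem \ref{thm:apriori} show that $h\to\infty$ as $t\to T$, so $h\asymp(T-t)^{-2}$. The estimates \eqref{eqt:rates} now follow from Theorem \ref{thm:apriori} and the inequalities $h\le\|\om\|_{L^1}\le L\|\om\|_{L^\infty}$ and $\max_{\cS(t)}u_x\ge4h/(\pi L)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(1) The degenerate zeros in $\cS(t)$ form a compact set that moves with the flow. Suppose that each of them has $u_x\le0$ at some time. By Corollary \ref{cor:particle}(1) and compactness, they all have $u_x<0$ at some common time $t_0<T$, and Theorem \ref{thm:main} applies from that time. On $[0,t_0]$ the quantities in \eqref{eqt:rates} are continuous and positive, where for $\max_{\cS(t)} u_x$ we use Corollary \ref{cor:particle}(1) again.

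(2) At a degenerate zero of $\theta_0'$ we have $\theta_0=0$, so $\Hil(\theta_0')<0$ there by \eqref{eqt:Theta}. Thus $|\om_0|+|\om_0'|+\max\{-\Hil(\om_0),0\}$ is positive on the given interval when $\om_0=\theta_0'$. This property is stable under the perturbations considered, and it implies \eqref{eqt:N}.

(3) This is the case of (2) in which $\theta_0$ is the primitive of $\om_0$.
\end{proof}

It remains to prove Theorem \ref{thm:apriori}. In doing so we allow $T$ to be finite or infinite.

\section{Concavity in the stretching region}\label{sec:concavity}
In this section we show that $\ln v$ and $\ln J$ are almost concave in $x$ wherever $v$ dominates $|\om|$. Assumption \eqref{eqt:N} is not used here.

\subsection{A weighted inequality}
We first need an elementary estimate for functions of one variable.

\begin{lemma}\label{lem:weighted}
Let $\xi\in C^2([0,\sigma_1])$ be positive, non-decreasing and concave, and put $b(\sigma)=\sigma_1-\sigma$. Let $P\in C^1$ and let $R\ge0$ be continuous, with $(P')^2\le-2R\,\xi''/\xi$. Then
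\[
\int_0^{\sigma_1}bP^2\le\frac56\bigg[\Big(\int_0^{\sigma_1}P\Big)^2+3\int_0^{\sigma_1}bR\bigg].
\]
\end{lemma}

\begin{proof}
By scaling, we may take $\sigma_1=1$. Let $\bar P=\int_0^1P$ and
\[
\tilde P(\sigma)=P(\sigma)-\bar P=\int_0^1\big(\mathbf 1_{r<\sigma}-b(r)\big)P'(r)\dd r .
\]
Completing the square in $\bar P$, we find
\begin{align*}
\int bP^2-\frac56\bar P^2&=-\frac{\bar P^2}3+2\bar P\int b\tilde P+\int b\tilde P^2\\
&\le3\Big(\int b\tilde P\Big)^2+\int b\tilde P^2=\iint k(r,r')P'(r)P'(r')\dd r\dd r',
\end{align*}
where the symmetric kernel $k$ is given for $r\le r'$ by
\[
k(r,r')=r\,b(r')\Big(\frac34r'b(r)+\frac{b(r)+b(r')}2\Big).
\]
The bracket is at most $1+r'/4$. Hence $0\le k(r,r')\le\frac54b(r)\min\{r,r'\}$ for all $r,r'$. The hypothesis implies
\[
|P'(r)P'(r')|\le\frac{R(r)}{\xi(r)}|\xi''(r')|+\frac{R(r')}{\xi(r')}|\xi''(r)| .
\]
Finally, $\int_0^1\min\{r,r'\}|\xi''(r')|\dd r'=\xi(r)-\xi(0)-r\xi'(1)\le\xi(r)$. So the double integral is at most $\frac52\int bR$.
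\end{proof}

\subsection{The pointwise estimates}

\begin{theorem}\label{thm:concavity}
There is a constant $C_0\ge1$, depending only on $\om_0$, such that at every $(x,t)$ with $0<20|\om|\le v$,
\begin{equation}\label{eqt:logconcave}
(\ln v)_{xx}\le\frac{C_0}{v^2},\qquad(\ln J)_{xx}\le\frac{C_0}{v^2},
\end{equation}
and, with an absolute constant $C$,
\begin{equation}\label{eqt:distortion_pointwise}
|(\ln J)_{xx}|+(\ln J)_x^2\le C\cD,\qquad\cD:=\frac{C_0}{v^2}-(\ln v)_{xx}+(\ln v)_x^2 .
\end{equation}
\end{theorem}

\begin{proof}
We follow the particle that reaches $x$ at time $t$. By reflection, we may assume that $f=-\om>0$ along it. We use the new time variable $\sigma$ defined by $\mathrm{d}\sigma=f\dd t$, which runs over an interval $[0,\sigma_1]$. A prime denotes $\mathrm{d}/\mathrm{d}\sigma=f^{-1}D_t$, and $C_*$ denotes various constants that depend only on $\om_0$.

\emph{Step 1: a system of ODEs.} Set
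\[
V=\frac vf,\quad p=f_x,\quad P=u_{xx},\quad W=f_x^2-2ff_{xx},\quad q_0=\frac Q{f^2},\quad q_1=\frac{Q_x}f .
\]
Differentiating $D_tf=u_xf$ and \eqref{eqt:riccati} in $x$ gives
\begin{gather*}
D_tp=fP,\qquad D_tP=-fp-Q_x,\qquad D_tW=-2f^2u_{xxx},\\
D_t(fu_{xxx})=-f\,(p^2+ff_{xx}+Q_{xx}).
\end{gather*}
Together with \eqref{eqt:R} and \eqref{eqt:monotone}, this yields
\begin{equation}\label{eqt:system}
\begin{gathered}
V'=-\tfrac12(1+V^2)-q_0,\qquad p'=P,\qquad P'=-p-q_1,\\
W''+W=2p^2-P^2+3R,\qquad q_1^2\le q_0R .
\end{gathered}
\end{equation}
Since $V$ decreases and $V(\sigma_1)\ge20$, it is positive on $[0,\sigma_1]$, and $(1/V)'\ge1/2$. Also $v\le C_*J$, because $v/J$ decreases. From now on, $f$, $v$ and $J$ without an argument are evaluated at the final point $(x,t)$. We have shown that
\begin{equation}\label{eqt:initial}
\sigma_1\le\frac{2f}v\le\frac1{10},\qquad|W'(0)|\le C_*f(0)=C_*\frac fJ\le C_*\frac fv,\qquad|W(0)|+|p(0)|\le C_* .
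\end{equation}

\emph{Step 2: monotone quantities.} Put $b=\sigma_1-\sigma$ and $\mu=P/(V+\tan b)$. For $1\le c\le3/2$, define
\[
\cE_c=W'\cos b-W\sin b+\frac{2cP^2\cos b}{V+\tan b}.
\]
By \eqref{eqt:system},
\begin{align*}
\frac1{\cos b}\Big(\frac{P^2\cos b}{V+\tan b}\Big)'&=\mu^2(V+\tan b)\tan b-2\mu(p+q_1)+\mu^2\Big(\frac{1+V^2}2+q_0+\sec^2b\Big)\\
&=\frac12P^2+\frac32\mu^2\sec^2b-2\mu p+(\mu^2q_0-2\mu q_1).
\end{align*}
The last bracket is at least $-R$. Therefore,
\begin{align*}
\frac{\cE_c'}{\cos b}&\ge(c-1)P^2+(3-2c)R+2p^2-4c\mu p+3c\mu^2\\
&\ge(c-1)P^2+(3-2c)R+\Big(2-\frac{4c}3\Big)p^2\ge0 .
\end{align*}
At the two ends, by \eqref{eqt:initial} and $W'=-2fu_{xxx}$,
\[
\cE_c(0)\ge-C_*\frac fv,\qquad\cE_c(\sigma_1)=2fv\big[-(\ln v)_{xx}+(c-1)(\ln v)_x^2\big].
\]
The choice $c=1$ gives $(\ln v)_{xx}\le C_*/v^2$. We take $C_0$ at least twice as large as every constant $C_*$ in this proof, so that $\cD\ge C_*/v^2$. The choice $c=5/4$ then gives
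\begin{equation}\label{eqt:dissipation}
\int_0^{\sigma_1}(p^2+P^2+R)\dd\sigma\le10fv\cD .
\end{equation}

\emph{Step 3: the Jacobian.} Differentiating $f=-J\om_0(\alpha)$ twice in $x$, we obtain
\begin{equation}\label{eqt:Y}
Y:=\int_0^{\sigma_1}P\dd\sigma=p(\sigma_1)-p(0)=f(\ln J)_x,\qquad W(\sigma_1)-W(0)=-Y^2-2f^2(\ln J)_{xx}.
\end{equation}
On the other hand, Duhamel's formula for $W$ and \eqref{eqt:initial} show that
\begin{equation}\label{eqt:duhamel}
\Big|W(\sigma_1)-W(0)-\int_0^{\sigma_1}(2p^2-P^2+3R)\sin b\dd\sigma\Big|\le C_*\frac{f^2}{v^2}.
\end{equation}
By \eqref{eqt:dissipation} and $\sigma_1\le2f/v$, both $Y^2$ and $|W(\sigma_1)-W(0)|$ are at most $Cf^2\cD$. This proves \eqref{eqt:distortion_pointwise}.

It remains to bound $(\ln J)_{xx}$ from above. Let $\xi=\exp(\frac12\int_0^\sigma V)$ and $r=\int_0^\sigma p$. Then $\xi'>0$, $-2\xi''/\xi=q_0+\frac12$ and $(P+r)'=-q_1$. So Lemma \ref{lem:weighted} applies to $P+r$. Write $\|P\|_b^2=\int bP^2$. Since $|r|\le\sigma_1(|p(0)|+\|P\|_b)$, we get
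\[
\|P\|_b\le\sqrt{5/6}\,\Big(Y^2+3\int bR\Big)^{1/2}+2\sigma_1^2\big(|p(0)|+\|P\|_b\big).
\]
As $\sigma_1\le1/10$, it follows that $\|P\|_b^2\le\frac9{10}(Y^2+3\int bR)+C_*\sigma_1^2$. We insert this and $\frac9{10}b\le\sin b\le b$ into \eqref{eqt:duhamel} to obtain
\[
W(\sigma_1)-W(0)\ge-Y^2-C_*f^2/v^2 .
\]
By \eqref{eqt:Y}, this is the second inequality in \eqref{eqt:logconcave}.
\end{proof}

\subsection{Admissible intervals}
Let $\eta=\eta_0/\sqrt{C_0}$, where $\eta_0\le1/4$ is an absolute constant to be fixed in \eqref{eqt:constants}. We call a compact interval $I$ \emph{admissible} at time $t$ if $\om\ne0$ in its interior and
\begin{equation}\label{eqt:admissible}
v>0\ \text{ and }\ v\ge20|\om|\ \text{ on }I,\qquad\int_I\frac{\mathrm{d}x}v\le\eta .
\end{equation}
On such an interval the error terms in Theorem \ref{thm:concavity} can be absorbed. Let $E$ solve $-E_{xx}=C_0/v^2$ on $I$ with $E=0$ on $\partial I$, and set
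\[
w=ve^E .
\]

\begin{lemma}\label{lem:distortion}
On an admissible interval $I$, we have $0\le E\le2\eta_0^2$, and the functions $\ln w$ and $\ln J+E$ are concave. There are absolute constants $C,\kappa\ge1$, independent of $\eta_0$, such that for every subinterval $I'\subset I$,
\begin{equation}\label{eqt:distortion}
\frac{\max_{I'}J}{\min_{I'}J}\le C\Big(\frac{\max_{I'}w}{\min_{I'}w}\Big)^\kappa .
\end{equation}
\end{lemma}

\begin{proof}
The concavity statements are \eqref{eqt:logconcave}. The first inequality in \eqref{eqt:logconcave} can also be written as
\[
\partial_x\arctan\big(v_x/\sqrt{C_0}\big)\le\sqrt{C_0}/v .
\]
Suppose that $v_x(y)\le0$. To the right of $y$ we then have $v_x\le\sqrt{C_0}$, and hence $v\le e^{\eta_0}v(y)\le2v(y)$. By \eqref{eqt:admissible}, the distance from $y$ to the right endpoint is at most $2\eta v(y)$. If $v_x(y)\ge0$, the same holds for the left endpoint. Green's function of $I$ is bounded by the distance to $\partial I$, so
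\[
0\le E\le C_0\int_I\frac{\dist(y,\partial I)}{v(y)^2}\dd y\le2C_0\eta^2=2\eta_0^2 .
\]

For \eqref{eqt:distortion}, suppose first that $\osc_{I'}\ln w\le1$, and let $d=\dist(\cdot,\partial I')$. A concave function $\phi$ on $I'$ with oscillation at most $1$ satisfies $\int d|\phi''|\le2$, $d|\phi'|\le1$ and $\int|\phi'|\le2$. We apply this to $\ln w$ and to $E$. Since $\cD=-(\ln w)_{xx}+((\ln w)_x-E_x)^2$, \eqref{eqt:distortion_pointwise} gives
\[
\int_{I'}d\,\big(|(\ln J)_{xx}|+(\ln J)_x^2\big)\dd x\le C .
\]
Hence $|I'|\,|(\ln J)_x|\le C$ at some point of the middle third of $I'$. Integrating from this point, we find $\int_{I'}|(\ln J)_x|\le C+2\int_{I'}d\,|(\ln J)_{xx}|\le C$. Finally, since $\ln w$ is concave, a general $I'$ is a union of at most $2+2\osc_{I'}\ln w$ intervals of the kind just treated.
\end{proof}

We now fix
\begin{equation}\label{eqt:constants}
\eps=\frac1{2\kappa},\qquad\eta_0=\frac{\sqrt\eps}4,\qquad\text{so that}\qquad v\le w\le e^{\eps/8}v .
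\end{equation}

\section{Particles that keep being stretched}\label{sec:averages}
To use \eqref{eqt:distortion} we must compare values of $w$, and concavity alone does not prevent $w$ from being very small at an endpoint. The missing information comes from $Q$. By \eqref{eqt:riccati}, $Q$ cannot be large for long at a particle that remains stretched. We show that this restricts the solution around the particle at all scales.

\subsection{Local averages}
Fix non-negative functions $\psi_1,\psi_2\in C_c^\infty((-1,1))$ with integral $1$. Let $x(t)$ be a trajectory, and let $G$ and $Q$ be given by \eqref{eqt:GQ} along it. Given $t_0\in[0,T)$ and $\delta_0>0$, define $\delta(t)>0$ and $g_j(t)$ on $[0,T)$ by
\begin{equation}\label{eqt:averages}
\delta'=\delta\re G(i\delta),\quad\delta(t_0)=\delta_0,\qquad g_j(t)=\int_\R Z\big(x(t)+\delta(t)y,t\big)\psi_j(y)\dd y .
\end{equation}

\begin{lemma}\label{lem:averages}
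There is a constant $C$, depending only on $\psi_1$ and $\psi_2$, such that
\[
\big|g_j'-\tfrac12g_j^2\big|+|g_1-g_2|^2\le CQ,\qquad j=1,2 .
\]
\end{lemma}

\begin{proof}
Let $\Gamma(\zeta,t)=G(\delta(t)\zeta,t)$ and $\lambda=\re\Gamma(i)$. The Dirichlet integral of $\Gamma$ is $\pi Q$, so $|\Gamma'(\zeta)|\le\sqrt Q/\im\zeta$ by the mean value inequality. Thus $|\Gamma(\zeta)-\Gamma(i)|$ is at most $\sqrt Q$ times the hyperbolic distance from $\zeta$ to $i$. By \eqref{eqt:G} and the formula $\Gamma'(\zeta)=\frac1\pi\int_\R\frac{\im\Gamma'(y)}{y-\zeta}\dd y$,
\[
\partial_t\Gamma-\frac{\Gamma^2}2=-Q+\frac1\zeta\int_0^\zeta y^2\Gamma'(y)^2\dd y-\frac\zeta\pi\int_\R\frac{\re\Gamma(y)-\lambda}{y-\zeta}\,\im\Gamma'(y)\dd y .
\]
Let $|\zeta|\le2$. The middle term is at most $4Q(\im\zeta)^{-2}$. By Stokes' theorem, the last integral equals $\iint_{\C_+}\mathrm{d}\phi\wedge\mathrm{d}\im\Gamma$, where $\phi(y)=(\re\Gamma(y)-\lambda)/(\bar y-\zeta)$ for $y\in\C_+$. Since $|\bar y-\zeta|\ge\frac15|y+i|\im\zeta$, we have $\|\nabla\phi\|_{L^2(\C_+)}\le C\sqrt Q(\im\zeta)^{-2}$. Altogether,
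\[
\big|\partial_t\Gamma-\tfrac12\Gamma^2\big|+|\Gamma-\Gamma(i)|^2\le CQ(\im\zeta)^{-2},\qquad\zeta\in\C_+,\ |\zeta|\le2 .
\]

Suppose that $\Psi$ is holomorphic, continuous up to $\R$, and bounded by $(\im\zeta)^{-2}$ on this half-disc. Its third primitive based at $i$ is then bounded on $[-1,1]$ by an absolute constant. Hence $|\int_\R\Psi\varphi|\le C\|\varphi'''\|_{L^1}$ for all $\varphi\in C_c^\infty((-1,1))$. We use this with $\varphi_j=-y\psi_j'$, which has integral $1$. Because $Z(x+\delta y)=(y\Gamma)'$, we have $g_j=\int\Gamma\varphi_j$. It follows first that $|g_j-\Gamma(i)|\le C\sqrt Q$, and then that
\[
g_j'-\tfrac12g_j^2=\int_\R\Big(\partial_t\Gamma-\tfrac12\Gamma^2+\tfrac12(\Gamma-g_j)^2\Big)\varphi_j\dd y=O(Q).\qedhere
\]
\end{proof}

\subsection{Persistent and quiet particles}
Consider a particle with $v_0:=v(t_0)>0$. We call it \emph{persistent} at $t_0$ if $t_0+1/v_0<T$ and $u_x\ge0$ at time $t_0+1/v_0$. By Corollary \ref{cor:particle} and \eqref{eqt:riccati},
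\begin{align}
&\text{if it is persistent, then}&&\int_{t_0}^{t_0+1/v_0}Q\dd t\le3v_0;\label{eqt:persistent}\\
&\text{if it is not, then}&&u_x(t)\le2v_0\ \text{ and }\ J(t)\le e^2J(t_0)\ \text{ for all }t\in[t_0,T).\label{eqt:nonpersistent}
\end{align}
We call it \emph{quiet} at $t_0$, with constant $\Lambda$, if $u_x(t_0)\ge0$ and $\int Q\dd t\le\Lambda v_0$ over some subinterval of $[0,T)$ of length $1/(\Lambda v_0)$ that has $t_0$ as an endpoint. A persistent particle is quiet with $\Lambda=3$. For a quiet particle, $v_0\ge s(t_0)$.

\begin{lemma}\label{lem:quiet}
A particle with $u_x>0$ on all of $[0,T)$ is quiet at all times, with a fixed constant.
\end{lemma}

\begin{proof}
This is clear if the particle is always persistent. Otherwise $T<\infty$, and $u_x$ is bounded along it by \eqref{eqt:nonpersistent}. Then $\int_0^TQ\dd t<\infty$ by \eqref{eqt:riccati}, while $v\ge2/(1+T)$. Any sufficiently large $\Lambda$ will do.
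\end{proof}

\begin{lemma}\label{lem:oscillation}
Let $g_*=\max_j|g_j(t_0)|$, $\Delta=|g_1(t_0)-g_2(t_0)|$ and $\gamma\in(0,1)$.
\begin{enumerate}
\item If the particle is quiet at $t_0$ and $\Delta\ge\gamma g_*$, then $g_*\le Cv_0$.
\item If the particle is persistent at $t_0$, and $\re g_j(t_0)\ge-v_0$ and $\gamma|\im g_j(t_0)|\le\Delta$ for $j=1,2$, then $\Delta\le Cv_0$.
\end{enumerate}
The constant $C$ depends only on $\gamma$, $\Lambda$, $\psi_1$ and $\psi_2$.
\end{lemma}

\begin{proof}
(1) Suppose that $g_*\ge Nv_0$ with $N$ large. There is an interval of length $1/(4g_*)$, with endpoint $t_0$, on which $\int Q\le\Lambda g_*/N$. By Lemma \ref{lem:averages} and a continuity argument, $|g_j|\le2g_*$ on this interval. Since $(g_1-g_2)'=\frac12(g_1+g_2)(g_1-g_2)+O(Q)$, we also have
\[
|g_1-g_2|\ge e^{-1/2}\gamma g_*-Cg_*/N\ge\gamma g_*/2
\]
there. Lemma \ref{lem:averages} now gives $\int Q\ge g_*/C$, which is a contradiction for large $N$.

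(2) Suppose that $\Delta\ge Nv_0$ with $N$ large. By (1), we may assume that $\Delta\le\gamma g_*/2$. Say $|g_1(t_0)|=g_*$. Then $|g_2(t_0)|\ge g_*/2$ and $|\im g_1(t_0)|\le g_*/2$. Thus $|\re g_1(t_0)|\ge g_*/2>v_0$, which forces $\re g_1(t_0)>0$. Put $r_j=1/g_j$ and $d=|r_1(t_0)-r_2(t_0)|$. Then
\[
\frac\Delta{g_*^2}\le d\le\frac1{g_*},\qquad0<\re r_1(t_0)\le\frac1{g_*},\qquad|\im r_1(t_0)|\le\frac d\gamma .
\]
On $[t_0,t_0+3/g_*]$ we have $\int Q\le3\Delta/N$ by \eqref{eqt:persistent}. As long as $|r_j|\le4/g_*$, Lemma \ref{lem:averages} gives $|r_j'+\frac12|\le CQ/g_*^2$. For large $N$, a continuity argument therefore shows that
\[
\big|r_j(t)-r_j(t_0)+\tfrac12(t-t_0)\big|\le\frac d4,\qquad t\in[t_0,t_0+3/g_*].
\]
Let $t_1=t_0+2\re r_1(t_0)$. On the subinterval $[t_1,t_1+d]$ we have $|r_j|\le Cd$ and $|r_1-r_2|\ge d/2$, so $|g_1-g_2|\ge1/(Cd)$. Lemma \ref{lem:averages} gives $\int Q\ge1/(Cd)\ge\Delta/C$, which is again a contradiction.
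\end{proof}

\subsection{Slow variation}
The first part of Lemma \ref{lem:oscillation} implies that $w$ can only grow slowly away from a quiet endpoint.

\begin{proposition}\label{prop:slow}
Let $I$ be admissible at time $t_0$, and suppose that the particle at an endpoint $x_0$ of $I$ is quiet at $t_0$. Then, with $C$ depending only on $\Lambda$,
\begin{equation}\label{eqt:slow}
w(x)\le C\Big|\frac{x-x_0}{y-x_0}\Big|^\eps w(y)\qquad\text{for all }x,y\in I\text{ with }0<|y-x_0|\le|x-x_0| .
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $x_0=0$ is the left endpoint. Note that $w(0)=v_0$. We claim that
\begin{equation}\label{eqt:doubling}
w(x)\le\max\{2^\eps w(x/2),\,Cw(0)\},\qquad x\in I.
\end{equation}
Suppose that $w(x)>2^\eps w(x/2)$. By concavity, $(\ln w)_x\ge\eps/x$ on $[0,x/2]$. In \eqref{eqt:averages}, take $\delta_0=x/2$, and take $\psi_1$ and $\psi_2$ supported in $(0,\frac14)$ and $(\frac34,1)$, respectively. The numbers $a_j=\re g_j(t_0)+s(t_0)$ are averages of $v$. By \eqref{eqt:constants} and \eqref{eqt:admissible},
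\[
a_2\ge e^{\eps/8}a_1,\qquad2a_2\ge w(x/4)\ge v_0\ge s(t_0),\qquad|\im g_j(t_0)|\le a_j .
\]
Hence $g_*\le Ca_2\le C\Delta$. Lemma \ref{lem:oscillation}(1) gives $g_*\le Cv_0$, and so $w(x/4)\le Cw(0)$. By concavity again, $w(x)\le w(x/4)^4/w(0)^3\le Cw(0)$. This proves \eqref{eqt:doubling}.

Now \eqref{eqt:slow} is trivial unless $w(x)>w(y)$, in which case $w$ is increasing on $[0,y]$. It then follows by iterating \eqref{eqt:doubling} until $2^{-n}x\le y$.
\end{proof}

\section{The neighborhood of a stretched zero}\label{sec:zero}
From now on we assume \eqref{eqt:N}. This section shows that a particle can only be stretched by a large factor while an admissible interval joins it to a simple zero.

\subsection{Attached particles}
Let $\cZ$ be the set of zeros of $\om_0$ in $\cS(0)$ along whose trajectories $u_x>0$ on all of $[0,T)$. This set is finite. Indeed, for a fixed $t_0\in(0,T)$, the zeros in $\cS(0)$ with $u_x(t_0)\ge0$ form a compact set. By Corollary \ref{cor:particle}(1) and \eqref{eqt:N}, they are all simple, and therefore isolated.

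Choose $\beta_0>0$ so small that the intervals $[z-\beta_0,z]$ and $[z,z+\beta_0]$, $z\in\cZ$, have disjoint interiors, are admissible at time $0$, and contain no zero of $\om_0'$. We call these intervals the \emph{sides}. Then
\begin{equation}\label{eqt:outside}
J\lesssim1\ \text{ and }\ u_x\lesssim1\ \text{ on }[0,T),\quad\text{uniformly for }\alpha\in\cS(0)\setminus\bigcup_{z\in\cZ}(z-\beta_0,z+\beta_0).
\end{equation}
To see this, note that each such label has a neighborhood on which either $|\om_0|$ is bounded below, or $u_x<0$ at some fixed time. Corollary \ref{cor:particle} gives the bounds on this neighborhood, and the set of labels is compact.

By reflection, it is enough to consider a side $[z,z+\beta_0]$. On it, $|\om_0(z+\beta)|$ is increasing and comparable to $\beta$. We say that the label $z+\beta$, $0<\beta\le\beta_0$, is \emph{attached} at time $t$ if
\[
I_\beta(t)=X([z,z+\beta],t)
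\]
is admissible. Since $v>0$ on the trajectory of $z$, this means that $v/J\ge20|\om_0|$ on $[z,z+\beta]$ and $\int_z^{z+\beta}(J/v)\dd\alpha\le\eta$. As $v/J$ decreases in time, attachment is inherited by earlier times and by smaller $\beta$. Let $t_\beta\in[0,T]$ be the supremum of the times at which $z+\beta$ is attached. If $t_\beta<T$, then by continuity $I_\beta(t_\beta)$ is admissible, and
\begin{equation}\label{eqt:detach}
\text{either }v=20|\om|\text{ somewhere in }I_\beta(t_\beta),\qquad\text{or}\quad\int_{I_\beta(t_\beta)}\frac{\mathrm{d}x}v=\eta .
\end{equation}

When an admissible interval $I=I_\beta(t)$ is studied at a fixed time, we translate it to $I=[0,\delta]$. We write $K=\max_Iw$, and we let $x_*$ be a point where this maximum is attained. By Lemma \ref{lem:quiet}, estimate \eqref{eqt:slow} holds at the endpoint $0$ with a uniform constant.

\begin{lemma}\label{lem:attached}
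Let $I=I_\beta(t)$ be admissible, and let $N\ge1$. The constants in \emph{(1)} and \emph{(2)} may depend on $N$.
\begin{enumerate}
\item If $w$ varies by at most a factor $N$ on $[y,x]\subset I$, then $|\om(x)|\gtrsim x-y$.
\item If $Nw(x)\ge\max_{[0,x]}w$, then $|\om(x)|\asymp x$.
\item We have $\delta\lesssim K$, and $\int_{I\cap\{|\om|<\lambda\}}v\dd x\lesssim\lambda K$ for every $\lambda>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $z$ is a simple zero, \eqref{eqt:cauchy} gives
\begin{equation}\label{eqt:linear}
|\om(x)|\asymp\int_0^x\frac{J(x)}{J(y)}\dd y .
\end{equation}
Part (1) follows from this and \eqref{eqt:distortion}. In (2), concavity and \eqref{eqt:slow} show that $w$ varies by at most a factor $C(x/y)^\eps$ on $[y,x]$. Hence $J(x)/J(y)\lesssim(x/y)^{1/2}$, and \eqref{eqt:linear} gives the upper bound. The lower bound is (1) with $y=x/2$.

In (3), $\delta\le\eta K$ by \eqref{eqt:admissible}. For $k\ge0$, the set $\{e^{-k-1}K<w\le e^{-k}K\}$ consists of at most two intervals. By (1), the part of it where $|\om|<\lambda$ has measure $O(\lambda)$. Summing over $k$ completes the proof.
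\end{proof}

\subsection{The time of detachment}
The next proposition is the central step. It says that when a particle detaches, either its vorticity is already comparable to its strain, or its stretching is about to end.

\begin{proposition}\label{prop:detach}
Let $t_\beta<T$, and consider $I=I_\beta(t_\beta)=[0,\delta]$ at time $t_\beta$.
\begin{enumerate}
\item We have $v(\delta)\lesssim\|\om\|_{L^\infty}$.
\item If the particle at $\delta$ is persistent, then $v(\delta)\lesssim|\om(\delta)|$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eqt:detach}, one of the following holds:
\begin{itemize}
\item[(A)] $v(x_1)=20|\om(x_1)|$ for some $x_1\in[x_*,\delta]$;
\item[(B)] $v(x_1)=20|\om(x_1)|$ for some $x_1\in(0,x_*)$;
\item[(C)] $\int_I\mathrm{d}x/v=\eta$.
\end{itemize}
In all cases, $x_*\lesssim\|\om\|_{L^\infty}$ by Lemma \ref{lem:attached}(2). In case (B), the same lemma gives $w(x_1)\lesssim x_1$, and so by \eqref{eqt:slow},
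\begin{equation}\label{eqt:caseB}
K\lesssim(x_*/x_1)^\eps x_1\le x_* .
\end{equation}

(1) In case (A), $v(\delta)\le w(x_1)\lesssim\|\om\|_{L^\infty}$. In case (B) we use \eqref{eqt:caseB}. In case (C), \eqref{eqt:slow} gives
\[
\int_0^{x_*}\frac{\mathrm{d}x}v\lesssim\frac{x_*}K\lesssim\frac{\|\om\|_{L^\infty}}{v(\delta)} .
\]
For $k\ge0$, the part of $[x_*,\delta]$ where $e^k\le w/w(\delta)<e^{k+1}$ is an interval of length $O(\|\om\|_{L^\infty})$, by Lemma \ref{lem:attached}(1). So the integral over $[x_*,\delta]$ obeys the same bound, and $\eta\lesssim\|\om\|_{L^\infty}/v(\delta)$.

(2) Now both endpoints are quiet. Proposition \ref{prop:slow} gives
\begin{equation}\label{eqt:twosided}
w(y)\gtrsim K\big(\dist(y,\partial I)/\delta\big)^\eps,\qquad y\in I .
\end{equation}
If $y\le\delta/2$, then either $y\le x_*$ or $w(y)\ge w(\delta/2)\gtrsim K$. So Lemma \ref{lem:attached}(2) shows that
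\begin{equation}\label{eqt:half}
|\om(y)|\asymp y,\qquad0\le y\le\delta/2 .
\end{equation}
By \eqref{eqt:twosided} and \eqref{eqt:distortion}, $J(\delta/2)/J(y)\lesssim(\delta/\dist(y,\partial I))^{1/2}$ on $I$. Also, the concave function $\ln J+E$ has bounded oscillation on $[\delta/4,\delta/2]$, which implies $J\lesssim J(\delta/2)$ on $[\delta/2,\delta]$. By \eqref{eqt:linear} and \eqref{eqt:half}, we conclude that
\begin{equation}\label{eqt:upper}
|\om|\lesssim\delta\quad\text{on }I .
\end{equation}

Next, we form the averages \eqref{eqt:averages} around the particle at $\delta$, with $\delta_0=\delta$. We take $\psi_1$ supported in $(-1,-1+\gamma_0)$ and $\psi_2$ supported in $(-\frac34,-\frac12)$. By \eqref{eqt:half}, $|\im g_1|\lesssim\gamma_0\delta$ and $|\im g_2|\asymp\delta$. For a small $\gamma_0$ depending only on $\om_0$, it follows that $\Delta\gtrsim\delta\gtrsim|\im g_j|$. Moreover, $\re g_j\ge-s\ge-v(\delta)$, because $v>0$ on $I$. Lemma \ref{lem:oscillation}(2) yields
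\begin{equation}\label{eqt:lower}
v(\delta)\gtrsim\delta .
\end{equation}

In case (A), \eqref{eqt:upper} and \eqref{eqt:lower} give $w(x_1)\lesssim\delta\lesssim w(\delta)$. Since $w$ decreases on $[x_1,\delta]$, it varies by a bounded factor there, and so does $J$. As $|\om_0|$ is increasing on the side, $|\om(\delta)|\gtrsim|\om(x_1)|\gtrsim w(x_1)\ge v(\delta)$.

In cases (B) and (C) we have $K\lesssim\delta$. This follows from \eqref{eqt:caseB} in case (B), and from $\eta=\int_I\mathrm{d}x/v\lesssim\delta/K$ in case (C). By \eqref{eqt:lower}, $w(\delta)\gtrsim K$. Lemma \ref{lem:attached}(2) then gives $|\om(\delta)|\gtrsim\delta\gtrsim K\ge v(\delta)$.
\end{proof}

Define the running amplitude
\[
M(t)=1+\max_{0\le t'\le t}\|\om(t')\|_{L^\infty}.
\]

\begin{corollary}\label{cor:after}
Along the trajectory of $z+\beta$, for $t_\beta\le t'\le t<T$, we have $J(t)\lesssim J(t')$ and $u_x(t)\lesssim M(t)$.
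\end{corollary}

\begin{proof}
By Corollary \ref{cor:particle}(1), $J$ keeps decreasing once it has stopped increasing. So it suffices to take $t'=t_\beta$. If the particle is not persistent at $t_\beta$, we combine \eqref{eqt:nonpersistent} with Proposition \ref{prop:detach}(1). If it is persistent, then $u_x/|\om|\lesssim1$ at time $t_\beta$ by Proposition \ref{prop:detach}(2). This ratio decreases in time, which bounds $u_x$, and Corollary \ref{cor:particle}(2) bounds the growth of $J$.
\end{proof}

\section{The a priori estimate}\label{sec:proof}
We now prove Theorem \ref{thm:apriori} by bounding in turn the strain, the amplitude and the length of the support.

\subsection{The strain}
In general, $\Hil(\om)$ is not bounded in terms of $\|\om\|_{L^\infty}$. Here such a bound holds from above, because log-concavity rules out logarithmic peaks. The next lemma uses the classical subharmonic method for conjugate functions (see, e.g., \cite{Pic72}).

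\begin{lemma}\label{lem:levelsets}
If $\lambda\ge2\|\om\|_{L^\infty}$, then
\[
\lambda^2\,\big|\{u_x>2\lambda\}\big|\le\|\om\|_{L^\infty}^2\,\big|\cS(t)\cap\{u_x>\lambda/2\}\big| .
\]
\end{lemma}

\begin{proof}
Let $\Phi(a+ib)$ equal the harmonic function $b^2-(a-\lambda)^2$ for $a\ge\lambda$, and its positive part for $a<\lambda$. Then $\Phi$ is continuous and subharmonic on $\C$, and it vanishes near $0$. So $\Phi(Z)$ is subharmonic on $\C_+$ and vanishes outside a bounded set. We bound $\Phi(Z(iy))$ by its Poisson integral, multiply by $y$ and let $y\to\infty$. This gives $\int_\R\Phi(u_x-i\om)\dd x\ge0$. The integrand is at most $\om^2\mathbf 1_{\{u_x>\lambda/2\}}-\lambda^2\mathbf 1_{\{u_x>2\lambda\}}$.
\end{proof}

\begin{proposition}\label{prop:strain}
We have $\max_{\cS(t)}v\lesssim M(t)$.
\end{proposition}

\begin{proof}
On each of the $n=2|\cZ|$ sides there is a largest admissible interval $I_\beta(t)$. Call these intervals $I^1,\dots,I^n$, and let $w_i$ and $K_i$ be the corresponding functions and their maxima. By \eqref{eqt:outside} and Corollary \ref{cor:after}, there is a constant $N\ge4$ such that $v\le NM/2$ on the rest of $\cS(t)$.

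Among the numbers $\lambda=100^jNM$, $j=0,\dots,n$, there is one for which no $K_i$ lies in $(\lambda/2,50\lambda)$. For this $\lambda$, the set $\cS(t)\cap\{u_x>\lambda/2\}$ is covered by the sets $\{w_i>\lambda/2\}$ with $K_i\ge50\lambda$. For each such $i$, the concavity of $\ln w_i$ implies
\[
\big|\{w_i>\lambda/2\}\big|\le2\,\big|\{w_i>5\lambda\}\big|\le2\,\big|I^i\cap\{u_x>2\lambda\}\big| .
\]
By Lemma \ref{lem:levelsets}, $|\{u_x>2\lambda\}|\le2N^{-2}|\{u_x>2\lambda\}|$. So this bounded open set is empty. Hence no $K_i$ is at least $50\lambda$, and $v\le\lambda/2\le100^nNM$ on $\cS(t)$.
\end{proof}

\subsection{The amplitude}

\begin{proposition}\label{prop:amplitude}
We have $M(t)^2\lesssim h(t)$.
\end{proposition}

\begin{proof}
Since $h\ge h(0)>0$, we may assume that $M=M(t)$ is large. Some particle has $|\om|=M-1$ at a time $t_1\le t$. By \eqref{eqt:outside}, its label lies on a side, say $z+\beta$. At time $t'=\min\{t_1,t_\beta\}$ the interval $I_\beta(t')=[0,\delta]$ is admissible, and $|\om(\delta)|\gtrsim M$ by Corollary \ref{cor:after}. By Proposition \ref{prop:strain},
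\[
w(\delta)\ge20|\om(\delta)|\gtrsim M\gtrsim K .
\]
Lemma \ref{lem:attached}(2) now shows that $\delta\gtrsim M$. Moreover, \eqref{eqt:slow} gives $w\gtrsim M$ on $[\delta/2,\delta]$, and so $u_x\gtrsim M$ there when $M$ is large.

Fix a non-negative $\psi\in C_c^\infty((\frac12,1))$ with integral $1$. The function $\Hil(\psi')$ is integrable and has mean zero. Hence, at time $t'$,
\[
M^2\lesssim M\delta\lesssim\int_\R u_x(x)\,\psi(x/\delta)\dd x=\int_\R\theta(\delta y)\,\Hil(\psi')(y)\dd y\lesssim\osc\theta\lesssim h(t').
\]
Since $h$ is non-decreasing, the proof is complete.
\end{proof}

\subsection{The length of the support}
Put $S=\sqrt h$. So far we have proved that $M+\max_{\cS(t)}v\lesssim S$. The following proposition completes the proof of Theorem \ref{thm:apriori}.

\begin{proposition}\label{prop:length}
We have $L(t)\lesssim S(t)$.
\end{proposition}

\begin{proof}
Fix $t$, and let $\tau_j=2^j/S(t)$ for $j\ge0$. We first show that
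\begin{equation}\label{eqt:memory}
L(t)\lesssim S(t)+\sum_{j:\ \tau_j\le t}S(t-\tau_j).
\end{equation}
We have $L(t)=\int_{\cS(0)}J(\alpha,t)\dd\alpha$. The labels in \eqref{eqt:outside} contribute $O(1)$. On each side, we group the labels by their times of detachment.

The labels with $t_\beta\ge t-\tau_0$ are attached at time $\max\{0,t-\tau_0\}$. By Lemma \ref{lem:attached}(3), they occupy a length $O(S(t))$ at that time. Since $u_x\lesssim S(t)$, this length grows by at most a bounded factor until time $t$.

Now let $\tau=\tau_j\le t$ and $t_1=\max\{0,t-2\tau\}$, and consider a label with $t_1\le t_\beta\le t-\tau$. By Corollaries \ref{cor:after} and \ref{cor:particle}(2), along its trajectory,
\[
J(t)\lesssim J(t_\beta),\qquad\tau|\om(t)|\lesssim\int_{t-\tau}^t|\om|\dd t'\le2\pi .
\]
Up to time $t_\beta$ we have $D_tJ\le vJ$ and $v>0$. Therefore,
\[
J(t)\lesssim\min\Big\{J(t_\beta),\frac1{\tau|\om_0|}\Big\}\le J(t_1)+\int_{t_1}^{t_\beta}vJ\,\mathbf 1_{\{|\om|<1/\tau\}}\dd t' .
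\]
The right side only involves times at which the label is attached. We integrate over all these labels and apply Lemma \ref{lem:attached}(3) with $\lambda=1/\tau$. Their total contribution to $L(t)$ is at most
\[
CS(t_1)+\frac C\tau\int_{t_1}^{t-\tau}S(t')\dd t'\lesssim S(t-\tau).
\]
This proves \eqref{eqt:memory}.

Fix $T'<T$, and let $\rho=\max\{2,\max_{[0,T']}L/S\}$. The lower bound in \eqref{eqt:h} gives $(1/S)'\le-1/(\pi\rho)$ almost everywhere on $[0,T']$. Hence, for $\tau_j\le t\le T'$,
\[
S(t-\tau_j)\le\frac{S(t)}{1+2^j/(\pi\rho)} .
\]
Inserting this into \eqref{eqt:memory} yields $L\lesssim S\ln\rho$ on $[0,T']$, and so $\rho\lesssim\ln\rho$. Thus $\rho$ is bounded independently of $T'$.
\end{proof}

\subsection{On the limiting profile}\label{sec:remarks}
Assume \eqref{eqt:N}, and let $x_0(t)$ be the midpoint of $\cS(t)$. By Theorem \ref{thm:main}, the rescaled vorticity
\[
\Omega(y,t)=(T-t)\,\om\Big(x_0(t)+\frac y{T-t},\,t\Big)
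\]
is uniformly bounded and supported in a fixed interval. Since $h\asymp(T-t)^{-2}$, the maximum of its primitive stays bounded away from zero. Hence every weak-$*$ limit of $\Omega(\cdot,t)$ as $t\to T$ is non-trivial and compactly supported, and it has mean zero because $\int_\R\Omega\dd y=(T-t)^2m$. Our estimates do not identify these limits. It remains open whether they are always self-similar profiles, and whether the leading profile of \cite{CHH21,HTW23} is the limit for generic data satisfying \eqref{eqt:N}. We also leave open the behavior of solutions in the second alternative of Corollary \ref{cor:main}(1), beyond the classes treated in \cite{LLR20,HQS26}.

\end{document}
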